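\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\HH{\mathbb H^3}
\def\cF{\mathcal F}
\def\cD{\mathcal D}
\def\cL{\mathcal L}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diag}{diag}

\title{The $L^2$-Alexander invariant near $t=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $L^2$-Alexander invariant of a knot is given by a Fuglede--Kadison determinant built from a deficiency one presentation of its group. For every knot we evaluate this determinant near $t=1$, up to an almost quadratic error. The corner of the $L^2$-Alexander torsion at $t=1$ turns out to come from the Seifert pieces alone. For closed hyperbolic $3$-manifolds we prove that the torsion is real analytic near $t=1$, with second order term given by the harmonic norm.
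\end{abstract}

\maketitle

\section{Introduction}

Fox calculus turns a deficiency one presentation of a knot group into a square matrix whose determinant is, up to an elementary factor, the Alexander polynomial. In 2006 Li and Zhang \cite{LZ} replaced the ordinary determinant by the Fuglede--Kadison determinant. From a Wirtinger presentation they obtained the $L^2$-Alexander invariant $\Delta^{(2)}_K(t)$, whose value at $t=1$ is $e^{\Vol(K)/6\pi}$ by L\"uck and Schick \cite{LS}. The main theorem of Dubois and Wegner \cite[Theorem 3.5]{DW} allows any deficiency one presentation, provided that the twisted Fox matrix is injective with positive determinant. They used it to evaluate the invariant of torus knots.

The theory has since been extended to $3$-manifolds by Dubois, Friedl and L\"uck \cite{DFL}, and Herrmann \cite{Her} completed the computation for graph manifolds. The proviso above is automatic by work of Liu \cite{Liu} and L\"uck \cite{Lu18}. Liu also proved continuity and the existence of a leading coefficient. He and, independently, Friedl and L\"uck \cite{FL} identified the degree with the Thurston norm. Duan \cite{Duan} identified the leading coefficient with a relative $L^2$-torsion, as conjectured by Ben Aribi, Friedl and Herrmann \cite{BFH}.

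For hyperbolic manifolds these results evaluate the invariant at $t=1$ and describe it as $t\to0,\infty$. To our knowledge the first order behaviour at $t=1$ was not known for any hyperbolic knot.

Our main result (Theorem~\ref{main}) evaluates the determinant of Dubois and Wegner near $t=1$, for every non-trivial knot and every deficiency one presentation. It gives
\[
\Delta^{(2)}_K(t)=t^a\,e^{\Vol(K)/6\pi}\max\{1,t\}^{1+\sigma(K)}\Big(1+O\big((t-1)^2\ln^6|t-1|\big)\Big),
\]
where $a$ is a normalizing exponent and $\sigma(K)$ is the Thurston norm carried by the Seifert pieces. The proof constructs an approximate inverse of the Fox matrix from Brownian motion in hyperbolic space. As an application we determine when Liu's upper bound $e^{\Vol/6\pi}$ for the leading coefficient is attained (Corollary~\ref{lead}). It follows that the relative $L^2$-torsion of a totally geodesic Seifert surface of minimal genus never satisfies the L\"uck--Schick volume formula.

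For a closed hyperbolic manifold we go one order further (Theorem~\ref{closed}). The symmetrically normalized torsion is real analytic near $t=1$, and
\[
\ln\tau^{(2)}(N,\phi)(e^s)=\frac{\Vol(N)}{6\pi}+\frac{\|\phi\|_{L^2}^2}{4\pi}\,s^2+O(s^4),
\]
where $\|\phi\|_{L^2}$ is the harmonic norm, studied in \cite{BD}. Thus the exponent $2$ is sharp for closed manifolds. For knots we do not prove a matching lower bound.

Section~\ref{S:back} collects known results and Section~\ref{S:main} states the main theorem. Section~\ref{S:approx} reduces it to the existence of approximate inverses, which are constructed in Section~\ref{S:cusp}. Section~\ref{S:closed} treats closed manifolds, using an estimate proved in the Appendix.

\section{Background on $L^2$-Alexander torsion}\label{S:back}

Our general reference is \cite{Lu02}. The letter $C$ denotes positive constants that may change from line to line. Let $\Gamma$ be a group and $\phi\colon\Gamma\to\R$ a homomorphism. For a matrix $A$ over $\C\Gamma$, the number $\|A\|_2^2=\tr A^*A$ is the sum of the squared moduli of its coefficients. If $A$ is square we put $\det A=\exp\tr\ln|A|$. This is the Fuglede--Kadison determinant if $A$ is injective, and $0$ otherwise. It is multiplicative for products and for block triangular matrices.

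Let $\psi_t(g)=t^{\phi(g)}g$ and $A_s=\psi_{e^s}(A)$. Then $(A^*)_s=(A_{-s})^*$ and $\tr A_s=\tr A$. If $g$ has infinite order, then $\det(g-1)_s=\max\{1,e^{s\phi(g)}\}$.

\begin{theorem}[{\cite[Theorem 5.1]{Liu}}]\label{liu}
If $\Gamma$ is finitely generated and residually finite, then $s\mapsto\ln\det A_s$ is either identically $-\infty$ or finite and convex.
\end{theorem}

Throughout, $N$ is a compact connected oriented irreducible $3$-manifold with infinite fundamental group $\Gamma$ and empty or incompressible toral boundary. The group $\Gamma$ is torsion-free and residually finite. We write $x_N$ for the Thurston norm and $\Vol(N)$ for the total volume of the hyperbolic pieces of the JSJ decomposition.

Let $\tau(s)=\tau^{(2)}(N,\phi)(e^s)$ be the $L^2$-Alexander torsion of \cite{DFL}, that is, the multiplicative $L^2$-torsion of the twisted cellular chain complex. It is defined up to a factor $e^{as}$, and $-\ln\tau$ is the weighted $L^2$-torsion of \cite{DW}. We remove the indeterminacy by setting
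\[
f_N(s)=\tfrac12\ln\big(\tau(s)\tau(-s)\big).
\]

\begin{theorem}\label{known}
\begin{enumerate}
\item The function $\tau$ is positive \cite{Liu,Lu18}, $\ln\tau-f_N$ is linear \cite{DFLs}, and $f_N(0)=\Vol(N)/6\pi$ \cite{LS}.
\item As $|s|\to\infty$, $f_N(s)-\frac12x_N(\phi)|s|$ has a finite limit $\ln C(N,\phi)$ \cite[Theorem 1.2]{Liu}. The number $C(N,\phi)$ is the \emph{leading coefficient}.
\item The function $f_N$ is the sum of the functions of the JSJ pieces. For a graph manifold, $f_N(s)=\frac12x_N(\phi)|s|$ \cite{DFL,Her}.
\end{enumerate}
\end{theorem}

If $\partial N\neq\emptyset$, then $\Gamma$ has presentations $\langle g_1,\dots,g_k\mid r_1,\dots,r_{k-1}\rangle$. Let $F$ be the Fox matrix of such a presentation, $F_j$ the result of deleting its $j$th column, and $v$ the column $(g_i-1)$, so that $Fv=0$. The next lemma is a combination of known facts.

\begin{lemma}\label{fox}
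For every deficiency one presentation and every $g_j\ne1$, the torsion is represented by $\tau(s)=\det(F_j)_s/\det(g_j-1)_s$. For every $N$, closed or not, $f_N$ is convex.
\end{lemma}

\begin{proof}
We argue as in \cite{Hil}. The presentation complex $X$ has $\chi(X)=0$, and $b_0^{(2)}=b_1^{(2)}=0$ by \cite[Theorem 4.1]{Lu02}. Hence $b_2^{(2)}=0$ and $\pi_2(X)=0$. So $X$ is homotopy equivalent to $N$, and the equivalence is simple by \cite{Wal}. The formula is now the expression of the torsion by minors \cite[Lemma 3.2]{DFL}.

If $N$ is closed, a Heegaard splitting gives a complex
\begin{equation}\label{heeg}
\Z\Gamma\xrightarrow{v'}\Z\Gamma^k\xrightarrow{F}\Z\Gamma^k\xrightarrow{v}\Z\Gamma,
\qquad \tau(s)=\frac{\det(F_{ij})_s}{\det(v'_i)_s\,\det(v_j)_s}.
\end{equation}
Here $v_j=g_j-1$ and $v'_i=g_i'-1$ for two systems of generators, $F_{ij}$ lacks row $i$ and column $j$, and $v_i',v_j\ne0$.

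By Theorem~\ref{known} it suffices to prove convexity for hyperbolic $N$. Choose $1\ne g\in\ker\phi$. After an elementary expansion and elementary base changes, $g-1$ is an entry of $v$, and also of $v'$ if $N$ is closed. The denominators then equal $1$, and Theorem~\ref{liu} applies.
\end{proof}

\section{The $L^2$-Alexander invariant of a knot near $t=1$}\label{S:main}

Let $K\subset S^3$ be a non-trivial knot with exterior $N$ and abelianization $\phi\colon\Gamma\to\Z$. Put $\Vol(K)=\Vol(N)$. The invariant $\Delta_K^{(2)}(t)$ is $\det\psi_t(F_1)$ for a Wirtinger presentation. It depends only on $|t|$ \cite{DW}, so we take $t>0$.

\begin{definition}[Seifert part of the Thurston norm]
Let $\sigma(N,\phi)$ be the sum of $x_S(\phi|_S)$ over the Seifert pieces $S$ of $N$. For a knot exterior we write $\sigma(K)$.
\end{definition}

\begin{theorem}\label{main}
For every non-trivial knot $K$ there is an even convex function $R_K\colon\R\to\R$ satisfying
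\[
0\le R_K(s)\le C s^2\ln^6|s|\qquad(0<|s|\le\tfrac12)
\]
with the following property. For every deficiency one presentation of the knot group and every generator $g_j\neq1$ there is $a\in\R$ such that
\begin{equation}\label{mainf}
\det\psi_t(F_j)=t^a\,e^{\Vol(K)/6\pi}\,\max\{1,t\}^{\sigma(K)+|\phi(g_j)|}\;e^{R_K(\ln t)}\qquad(t>0).
\end{equation}
The function $R_K$ vanishes identically if and only if $\phi$ vanishes on every hyperbolic piece.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The derivative of $\ln\Delta_K^{(2)}$ jumps by exactly $1+\sigma(K)$ at $t=1$. Since the degree gives the genus, the invariant determines the Seifert part and the hyperbolic part of the Thurston norm separately.
\item If $K$ is hyperbolic, then $\Delta^{(2)}_K(t)/\max\{1,t\}$ is differentiable at $t=1$.
\item For the torus knot $T(m,n)$ we have $R_K=0$ and $1+\sigma(K)=(m-1)(n-1)$. This is the formula found in \cite{DW}.
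\end{enumerate}
\end{remark}

We prove Theorem~\ref{main} at the end of Section~\ref{S:cusp}.

\section{Approximate inverses of the Fox matrix}\label{S:approx}

In this section $\partial N\ne\emptyset$. Deleting a column of $F$ is a special case of multiplying $F$ by a rectangular matrix, and the formula for $\tau$ holds in that generality.

\begin{lemma}\label{div}
For every $k\times(k-1)$ matrix $B$ over $\C\Gamma$,
\[
\det(FB)_s=\tau(s)\,\det(B\ \ v)_s .
\]
If $\det FB>0$, then $\ln\det(FB)_s-\ln\tau(s)$ is convex.
\end{lemma}

\begin{proof}
Let $e_j$ be the $j$th unit row. Twist the identity
\[
\begin{pmatrix}F\\ e_j\end{pmatrix}(B\ \ v)=\begin{pmatrix}FB&0\\ e_jB&g_j-1\end{pmatrix}
\]
and take determinants. Then use Lemma~\ref{fox} and Theorem~\ref{liu}.
\end{proof}

So it suffices to find a right multiple of $F$ whose determinant varies little with $s$. The device of twisting an already regularized positive matrix, used below, comes from \cite{Liu}.

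\begin{proposition}\label{jensen}
Suppose that for all large $Y$ there is a $k\times(k-1)$ matrix $B$ over $\R\Gamma$ with
\begin{equation}\label{hyp}
\|1-FB\|_2\le C\,\frac{\ln Y}{Y},\quad \|B\|_2\le CY\ln Y,\quad
\max_{\operatorname{supp}B}|\phi|\le CY(\ln Y)^{3/2}.
\end{equation}
Then $f_N(s)-f_N(0)=O(s^2\ln^6|s|)$ as $s\to0$.
\end{proposition}

\begin{proof}
Write $E=1-FB$. Let $p_\lambda$ be the spectral projection of $FF^*$ for $[0,\lambda]$. From $p_\lambda=p_\lambda E+p_\lambda FB$ we get $\|p_\lambda\|_2\le\|E\|_2+\sqrt\lambda\,\|B\|_2$. The choice $Y=\lambda^{-1/4}$ gives $\tr p_\lambda\le C\lambda^{1/3}$ for small $\lambda$. Therefore
\begin{equation}\label{ns}
\tr\ln^+\big(\lambda(FF^*)^{-1}\big)=\int_0^\lambda\tr p_\mu\,\frac{d\mu}\mu\le C\lambda^{1/3}.
\end{equation}

Now fix a small $s>0$. Take $Y=s^{-1}|\ln s|^{-3/2}$ and put
\[
\kappa=s^2|\ln s|^5,\qquad T=(1-E\ \ \ sF),\qquad M=TT^*.
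\]
Then $M=F\big(B(1-E)^*+s^2F^*\big)$. The function $s\phi$ is bounded on the support of $E$, uniformly in $s$. Hence for $|u|\le s$ we have $\|E_u\|_2^2\le C\kappa$ and
\[
\|T_u\|_2^2=k-1-2\tr E+O(\kappa).
\]
Since $\ln x\le x-1$ and $\tr|M_{\pm s}|\le\|T_s\|_2\|T_{-s}\|_2$, it follows that
\begin{equation}\label{up}
\ln\det M_{\pm s}\le-2\tr E+C\kappa .
\end{equation}

For a lower bound at $0$, note that $\tr M^{1/2}$ is the trace norm of $T$, so it is at least $\tr(1-E)$. This gives $\tr(M^{1/2}-1)\ge-\tr E$ and $\tr(M^{1/2}-1)^2\le C\kappa$. Treating $x\ge\frac14$ and $x<\frac14$ separately, one checks that
\[
\ln x\ge2(\sqrt x-1)-C|\ln s|(\sqrt x-1)^2-\ln^+(s^8/x)\qquad(x>0).
\]
As $M\ge s^2FF^*$, inequality \eqref{ns} gives $\tr\ln^+(s^8M^{-1})\le Cs^2$. Thus
\begin{equation}\label{low}
\ln\det M\ge-2\tr E-C\kappa|\ln s| .
\end{equation}
By Lemmas~\ref{fox} and \ref{div},
\[
0\le f_N(s)-f_N(0)\le\tfrac12(\ln\det M_s+\ln\det M_{-s})-\ln\det M .
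\]
By \eqref{up} and \eqref{low}, the right side is at most $C\kappa|\ln s|$.
\end{proof}

\section{$L^2$-Alexander torsion of cusped hyperbolic manifolds}\label{S:cusp}

Let $N$ be hyperbolic with $\partial N\neq\emptyset$. We identify its universal cover with the complement $\Omega\subset\HH$ of an invariant family of open horoballs with disjoint closures. Put $y(x)=\exp d(x,\Omega)$. In each horoball, $y$ is the height in suitable upper half-space coordinates. We write $\Delta=\operatorname{div}\operatorname{grad}$.

\begin{lemma}\label{harm}
There is a harmonic function $h$ on $\HH$ with $h(\gamma x)=h(x)+\phi(\gamma)$ and $|dh|\le Cy$. There is a smooth invariant function $V$ with $\Delta V\ge y^2$ and $|V|\le Cy^2\ln(2y)$.
\end{lemma}

\begin{proof}
If $u\in C_c^\infty(\Gamma\backslash\HH)$ has integral zero, then $\Delta w=u$ has a solution in $L^2$, because $0$ is an isolated simple eigenvalue. High in a cusp, the Fourier expansion of $w$ consists of a constant and exponentially decaying terms. So $w$ and $dw$ are bounded.

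Choose a smooth $h_0$ with the required equivariance that is affine in the horizontal coordinates of each horoball. On the quotient, $\Delta h_0$ has compact support and integral zero. Correcting $h_0$ by a function $w$ as above gives $h$.

Let $V_0,V_1$ be smooth invariant functions equal to $y^2\ln y$ and $y^2$ in the horoballs. There $\Delta V_0=2y^2$ and $\Delta V_1=0$, and the integral of $\Delta V_1$ over the quotient is positive. Choose $u\in C_c^\infty(\Gamma\backslash\HH)$ with $\Delta V_0+u\ge y^2$. Choose $a$ so that $\Delta w=u-a\Delta V_1$ is solvable. Take $V=V_0+aV_1+w$.
\end{proof}

Lift a smooth triangulation of $N$, with ordered vertices, to $\Omega$. By general position we may assume that its $1$-skeleton misses the countably many geodesics joining the centres of two horoballs. Intersection with such a geodesic $\ell$ defines a finitely supported $2$-cocycle $e_\ell$.

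\begin{lemma}\label{flow}
For all large $Y$ there is a finitely supported real $1$-cochain $b$ with
\[
\|e_\ell-\delta b\|_2\le C\,\frac{\ln Y}Y,\qquad\|b\|_2\le CY\ln Y,\qquad \max_{\operatorname{supp}b}|h|\le CY(\ln Y)^{3/2}.
\]
\end{lemma}

\begin{proof}
Let $\varrho$ be the distance to $\ell$ and $\theta$ the angle around it. Integrating $d\theta/2\pi$ over edges gives a cochain $\vartheta$ with $\delta\vartheta=e_\ell$. We shall cut off $\vartheta$.

Only finitely many edges come within distance $1$ of $\ell$. So $\varrho\ge2\varepsilon$ on the $1$-skeleton, for some $0<\varepsilon<\frac12$. Let $G(x,w)=(\coth d(x,w)-1)/4\pi$ be the Green function, and put
\[
U=\int_\ell G(\cdot,w)\,dw=\frac1{2\pi}\ln\coth\varrho .
\]
On $\{\varrho\ge\varepsilon\}$ the functions $U$, $e^{-2\varrho}$ and $|d\theta|^2$ are comparable.

Start Brownian motion with generator $\Delta$ from the arclength measure on $\ell$. Stop it at the first time $\mathsf t$ at which $y\ge Y$. Let $\nu$ be the distribution of the stopping point and $g$ the density of the occupation measure. The strong Markov property gives
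\[
U=g+\int G(\cdot,w)\,d\nu(w).
\]
Our cutoff is $\chi=g/U\in[0,1]$. The part of $\ell$ with $y<Y$ has length $O(\ln Y)$, and $|h|\le CY$ on it. On the two remaining rays $\mathsf t=0$, and $y$ grows exponentially with arclength. Hence
\begin{equation}\label{nu}
\int y^{-2}\ln y\;d\nu\le CY^{-2}\ln^2Y.
\end{equation}

\emph{Step 1: the energy of $\chi$.} Differentiate $1-\chi=\int (G/U)\,d\nu$ and apply the Cauchy--Schwarz inequality, using $\int G\,d\nu\le U$. On $\Omega'=\{y\le2,\ \varrho\ge\varepsilon\}$ we obtain
\begin{equation}\label{cs}
U|\nabla\chi|^2\le\int G(\cdot,w)\,|\nabla\ln G(\cdot,w)-\nabla\ln U|^2\,d\nu(w).
\end{equation}
Fix $w$ with $y(w)\ge Y$ and an endpoint $\xi$ of $\ell$. For $x\in\Omega'$ let $r=d(x,w)$, so that $r\ge\ln(y(w)/2)$. Let $\alpha$ and $\beta$ be the angles at $w$ and $x$ of the triangle $wx\xi$.

At $x$, the vector $\nabla\ln G$ points towards $w$ and has length $2+O(e^{-2r})$. The vector $\nabla\ln U$ has length $2+O(e^{-2\varrho})$ and makes an angle at most $2e^{-\varrho}$ with the direction of $\xi$. Therefore
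\[
|\nabla\ln G-\nabla\ln U|^2\le C(e^{-4r}+U+\beta^2).
\]
We average the right side over the sphere of radius $r$ about $w$. The identity $\tan\frac\alpha2\tan\frac\beta2=e^{-r}$ gives $\beta\le C\min\{1,e^{-r}/\alpha\}$, so the mean of $\beta^2$ is $O(re^{-2r})$. The mean of $G(\cdot,p)$ is the value of $G$ at distance $\max\{r,d(w,p)\}$. Integrating over $p\in\ell$ shows that the mean of $U$ is also $O(re^{-2r})$. Finally, $G(\cdot,w)$ times the area of the sphere is bounded. Integration in $r$, together with \eqref{nu} and \eqref{cs}, yields
\begin{equation}\label{energy}
\int_{\Omega'}U|\nabla\chi|^2\le CY^{-2}\ln^2Y.
\end{equation}

\emph{Step 2: the size of $g$.} Dynkin's formula for $V$ gives $\mathbb E_x\int_0^{\mathsf t}y^2\,dt\le CY^2\ln Y$ for every starting point $x$. This bounds both $\mathbb E_x\mathsf t$ and the expected quadratic variation of the martingale $h$ up to time $\mathsf t$. By Doob's inequality there is $C_1$ such that, from any starting point, $h$ changes by $C_1Y\sqrt{\ln Y}$ before time $\mathsf t$ with probability at most $\frac12$. By the strong Markov property, it changes by $n$ times this amount with probability at most $2^{-n}$. The expected remaining lifetime is again at most $CY^2\ln Y$. Taking $n=\lceil10\ln Y\rceil$, we find $L=CY(\ln Y)^{3/2}$ such that
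\begin{equation}\label{mass}
\int g\le CY^2\ln^2Y,\qquad\int_{|h|\ge L}g\le Y^{-2}.
\end{equation}

\emph{Step 3: the cochain.} Regard $\chi$ as a $0$-cochain and put $b_0=\chi\cup\vartheta$. Then
\[
e_\ell-\delta b_0=(1-\chi)\cup e_\ell-\delta\chi\cup\vartheta .
\]
On the fixed finite support of $e_\ell$ we have $1-\chi\le C\int y^{-2}d\nu$. So the first term is $O(Y^{-2}\ln^2Y)$.

On the $\varepsilon$-neighbourhood of an edge, $\chi$ satisfies $\Delta\chi+2\langle\nabla\ln U,\nabla\chi\rangle=0$. The coefficients and their derivatives are uniformly bounded there, and $U$ varies by a bounded factor. By interior elliptic estimates, $|\delta\chi|^2$ on the edge is at most $C$ times the integral of $|\nabla\chi|^2$ over this neighbourhood. The neighbourhoods have bounded overlap and $|\vartheta|^2\le CU$. Hence \eqref{energy} gives $\|\delta\chi\cup\vartheta\|_2\le CY^{-1}\ln Y$.

On each edge, $|b_0|^2\le C\chi^2U\le Cg$, evaluated at the initial vertex. Apply the mean value property of $g$ near the vertices and \eqref{mass}. We get $\|b_0\|_2\le CY\ln Y$, and the part of $b_0$ on edges meeting $\{|h|>2L\}$ has norm $O(1/Y)$. Discard this part, and approximate the rest within $1/Y$ by its restriction to finitely many edges. Since $\delta$ is bounded, the resulting cochain $b$ has the stated properties.
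\end{proof}

\begin{proposition}\label{cusped}
If $N$ is hyperbolic with $\partial N\ne\emptyset$, then $f_N(s)-f_N(0)=O(s^2\ln^6|s|)$.
\end{proposition}

\begin{proof}
With real coefficients, $H^2_c(\Omega)\cong H_1(\Omega,\partial\Omega)\cong\widetilde H_0(\partial\Omega)$. So the classes of the $e_\ell$ span $H_c^2(\Omega)$. A homotopy equivalence from the presentation complex to $N$ induces an equivariant cochain map $\iota$ from the finitely supported cochains of $\Omega$ to the complex of columns
\[
\R\Gamma\xrightarrow{v}\R\Gamma^k\xrightarrow{F}\R\Gamma^{k-1}.
\]
The map $\iota$ is bounded in $l^2$ and is an isomorphism on cohomology. It sends cochains supported in $\{|h|\le L\}$ to columns supported in $\{|\phi|\le L+C\}$.

Write the $i$th unit column as a finite sum $Fb'+\sum a_\ell\,\iota(e_\ell)$, independently of $Y$. Let the $i$th column of $B$ be $b'+\sum a_\ell\,\iota(b_\ell)$, with $b_\ell$ from Lemma~\ref{flow}. Then \eqref{hyp} holds, and Proposition~\ref{jensen} applies.
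\end{proof}

We return to an arbitrary manifold $N$ as in Section~\ref{S:back}.

\begin{corollary}\label{lead}
For every $\phi\in H^1(N;\R)$,
\[
f_N(s)=\frac{\Vol(N)}{6\pi}+\frac{\sigma(N,\phi)}2|s|+R(s),
\]
where $R$ is even, convex, non-negative and $O(s^2\ln^6|s|)$ as $s\to0$. If $\phi$ vanishes on every hyperbolic piece, then $R=0$ and $C(N,\phi)=e^{\Vol(N)/6\pi}$. Otherwise $R\ne0$ and $C(N,\phi)<e^{\Vol(N)/6\pi}$.
\end{corollary}

\begin{proof}
By Theorem~\ref{known}, $R$ is the sum of $f_H-f_H(0)$ over the hyperbolic pieces $H$. Apply Lemma~\ref{fox} and Proposition~\ref{cusped}. If $N$ itself is closed and hyperbolic, use Theorem~\ref{closed} below in place of the proposition. If $\phi|_H=0$, then $f_H$ is constant.

If $\phi$ is non-zero on some hyperbolic piece, then $x=\sum x_H(\phi|_H)$ is positive. The convex function $R(s)-xs/2$ tends to $\ln C(N,\phi)-\Vol(N)/6\pi$ as $s\to\infty$. So it is non-increasing, and $R\neq0$. It is negative for small $s>0$, hence so is its limit.
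\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{fox} and Theorem~\ref{known}, $\ln\det(F_j)_s$ differs from $f_N(s)+\frac12|s\phi(g_j)|$ by a linear function. Corollary~\ref{lead} gives \eqref{mainf}.
\end{proof}

\begin{remark}
Liu \cite{Liu} asked whether $C(N,\phi)$ measures a volume of the guts, and \cite[Section 1.2]{BFH} anticipates a L\"uck--Schick formula for manifolds cut along surfaces. Let $\Sigma$ be a totally geodesic Seifert surface of minimal genus for a hyperbolic knot, such as that of the $(3,3,3)$ pretzel knot \cite[Example 3.1]{AS}. Cutting along $\Sigma$ gives a sutured manifold $M$ with geodesic boundary and volume $\Vol(N)$. By \cite[Theorem 1.1]{Duan}, $\tau^{(2)}(M,\Sigma_-)=C(N,\phi)$. So for every such surface
\[
\tau^{(2)}(M,\Sigma_-)<e^{\Vol(M)/6\pi}.
\]
For an algebraic approach to the torsion of individual sutured manifolds, see \cite{Duan2}.
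\end{remark}

\section{Computation for closed hyperbolic manifolds}\label{S:closed}

Let $N=\Gamma\backslash\HH$ be closed. Let $\omega$ be the harmonic form representing $\phi$, let $h$ be a primitive of its lift, and put $\|\phi\|_{L^2}^2=\int_N|\omega|^2$.

\begin{theorem}\label{closed}
The function $f_N$ is real analytic near $0$, and
\[
f_N(s)=\frac{\Vol(N)}{6\pi}+\frac{\|\phi\|^2_{L^2}}{4\pi}\,s^2+O(s^4).
\]
In particular, for $\phi\ne0$ the $L^2$-Alexander torsion is not piecewise monomial.
\end{theorem}

On pairs consisting of a $1$-form and a function on $\HH$, let
\[
D(\alpha,u)=(*d\alpha+du,\ d^*\alpha).
\]
This operator is real and self-adjoint, its domain is the Sobolev space $W^1$, and $D^2$ is the Hodge Laplacian. Traces, trace class and $\|\cdot\|_2$ now refer to the von Neumann trace on $\Gamma$-equivariant operators. On operators of the form identity plus trace class, $\det=\exp\tr\ln|\cdot|$ is multiplicative and upper semicontinuous \cite{Br}.

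For an equivariant operator $T$ and imaginary $z$, put $T_z=e^{zh}Te^{-zh}$. Call $T$ \emph{analytic} if $T_z$ extends holomorphically in norm to a strip around the imaginary axis. Bounded operators of finite propagation are analytic, also between Sobolev spaces. So are products and inverses of analytic operators. On cellular cochains this construction gives the twist of Section~\ref{S:back}, up to the sign of $s$. Below, $T_s^*$ means $(T_s)^*$.

Fix a real even function $c$ with $c(0)=1$ and Fourier transform in $C_c^\infty$. We also write $c$ for $c(D)$, which has a smooth kernel of finite propagation. The operator $D+ic\colon W^1\to L^2$ is invertible. Put
\[
A=D(D+ic)^{-1},\qquad B=c(D+ic)^{-1}.
\]
Then $A_z=1-iB_z$, and $B_z$ is holomorphic in trace norm on a strip $|\operatorname{Re}z|<s_0$.

\begin{lemma}\label{compare}
The function $\ln\det A_s-f_N(s)$ is affine near $0$.
\end{lemma}

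\begin{proof}
Let $\cD=\left(\begin{smallmatrix}F&v'^*\\ v^*&0\end{smallmatrix}\right)$ be the operator $\delta+\delta^*$ from odd to even cochains of \eqref{heeg}. Column and row operations using $Fv=0$ and $v'F=0$ give
\[
\det\cD_s=\tau(s)\det(v^*v)_s\det(v'v'^*)_s .
\]
As $\Gamma$ is non-amenable, $v^*v$ and $v'v'^*$ are invertible. For an invertible holomorphic family $T_z$, the function $\ln\det T_z$ is harmonic. Here it is independent of $\operatorname{Im}z$, so it is affine. Thus $\ln\det\cD_s-f_N(s)$ is affine near $0$.

The complex of $L^2$-forms with differential in $L^2$ is homotopy equivalent to the cellular $l^2$-cochain complex, by bounded equivariant maps and homotopies of finite propagation. Indeed, Weil's \v Cech--de Rham argument for an invariant cover by small convex balls uses only a partition of unity and the bounded Poincar\'e homotopies of convex sets \cite{IL}.

In both complexes the Laplacians in degrees $0$ and $3$ are invertible. So the projections $d(d^*d)^{-1}d^*$ in degree $1$ and $d^*(dd^*)^{-1}d$ in degree $2$ are analytic. They split each complex, and likewise $D$ and $\cD$, into the part $d\colon\ker d^*\to\ker d$ in degrees $1,2$ and a sum of isomorphisms. Hence $A$ and $\cD$ are analytically homotopy equivalent as two-term complexes.

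Let $(p,p')$ be an equivalence, with $p'A=\cD p$. Its mapping cone is analytically contractible. So $(p',-\cD)$ has an analytic right inverse $\binom ab$, and $U=\left(\begin{smallmatrix}A&a\\p&b\end{smallmatrix}\right)$ is invertible. We have
\[
\begin{pmatrix}1&0\\p'&-\cD\end{pmatrix}U=\begin{pmatrix}A&a\\0&1\end{pmatrix}.
\]
All three operators are of the form identity plus trace class, since the cochain spaces have finite von Neumann dimension. Twist and take determinants. As $\ln\det U_s$ is affine near $0$, the lemma follows.
\end{proof}

For $0<\eta\le1$ and $|s|<s_0$ put
\[
T=\binom A{\eta B},\qquad f_\eta(s)=\tfrac12\tr\ln T_s^*T_s .
\]
Since $A_s+iB_s=1$, the operator $T_s^*T_s$ is invertible. So $f_\eta$ and $\partial_\eta f_\eta$ are real analytic in $s$. By monotonicity and upper semicontinuity, $f_\eta(s)\to\ln\det A_s$ as $\eta\to0$. The following estimate is proved in the Appendix.

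\begin{proposition}\label{uniform}
There are $C,\eta_0>0$ such that, for all $0<\eta\le\eta_0$ and $n\geq0$, the $n$th Taylor coefficient of $\partial_\eta f_\eta(s)$ at $s=0$ has modulus at most $C^{n+1}$.
\end{proposition}

We also need the spectral kernel of $D$. Its spectral density per unit volume is $O(1+\lambda^2)$. On $(-1,1)$ only coclosed $1$-forms contribute, and the density is $(1+\lambda^2)/2\pi^2$ \cite{CH}. So for $g$ supported in $(-1,1)$, the kernel of $g(D)$ is $\int g(\lambda)\Phi_\lambda\,d\lambda$. Here $\Phi_\lambda$ is invariant under $\mathrm{PSL}_2(\C)$, solves $*d\,\Phi_\lambda=\lambda\Phi_\lambda$, and equals $(1+\lambda^2)/6\pi^2$ times the identity on the diagonal.

Take polar coordinates about a point $o$, with radius $r$, and let $J$ be the Hodge star of $S^2$. For a covector $e$ at $o$, let $\xi$ be the corresponding linear function on $S^2$. Separation of variables leads to $w''=(2\sinh^{-2}r-\lambda^2)w$, and the regular solution gives
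\begin{equation}\label{Phi}
\begin{gathered}
\Phi_\lambda(\cdot,o)e=\frac1{4\pi^2}\Big(\frac{2w}{\sinh^2r}\,\xi\,dr+w'\,d\xi-\lambda w\,Jd\xi\Big),\\
w=\coth r\,\frac{\sin\lambda r}\lambda-\cos\lambda r .
\end{gathered}
\end{equation}
In particular $|\Phi_\lambda|+|\partial_\lambda\Phi_\lambda|\le C(1+r)e^{-r}$.

The next computation is an analogue of the Kubo--Greenwood formula for conductivity.

\begin{lemma}\label{kubo}
We have $\lim_{\eta\to0}f_\eta''(0)=\|\phi\|^2_{L^2}/2\pi$.
\end{lemma}

\begin{proof}
Let $P=T(T^*T)^{-1}T^*$, and let a dot denote $d/dz$ at $0$. The operator $\dot P=[h,P]$ is skew-adjoint and off-diagonal with respect to $P$, and $(1-P)\dot T=\dot PT$. Since $\tr\ln T_z^*T_z$ depends only on $\operatorname{Re}z$,
\[
f_\eta''(0)=2\,\partial_z\partial_{\bar z}\tr\ln T_z^*T_z\big|_{z=0}
=2\tr\big((T^*T)^{-1}\dot T^*(1-P)\dot T\big)=\|[h,P]\|_2^2 .
\]
Put $g(\lambda)=\eta c(\lambda)/(\eta c(\lambda)-i\lambda)=g_1+ig_2$. Then $P-\diag(1,0)=\left(\begin{smallmatrix}-g_1&g_2\\g_2&g_1\end{smallmatrix}\right)(D)$, and the kernels of $g_1(D)$ and $g_2(D)$ are real.

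Let $m(r)$ be the integral over $x\in N$ of the mean of $(h-h(x))^2$ on the sphere of radius $r$ about $x$. Since $h$ is harmonic, $m''+2\coth r\;m'=2\|\phi\|^2_{L^2}$, with $m(0)=m'(0)=0$. So $m(r)=\|\phi\|^2_{L^2}(r\coth r-1)$. The Hilbert--Schmidt norm of $g(D)(x,x')$ depends only on $d(x,x')$. Hence
\begin{equation}\label{moment}
f_\eta''(0)=2\|\phi\|^2_{L^2}\int_{\HH}|g(D)(x,o)|^2\,(r\coth r-1)\,dx .
\end{equation}

Fix an even $\beta\in C_c^\infty(-1,1)$ equal to $1$ near $0$. The function $(1-\beta)g$ is $O(\eta)$ in the Schwartz topology. By finite propagation speed, its kernel tends to $0$ in $L^2((1+r)\,dx)$. So we may replace $g$ by $\beta g$ and use \eqref{Phi}. As $\|\beta g\|_{L^1}\to0$, we may discard the ball $r\le1$ and the $dr$ component. For the same reason we may replace $w'$ by $\cos\lambda r+\lambda\sin\lambda r$, and $\lambda w$ by $\sin\lambda r-\lambda\cos\lambda r$.

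Let $I_1(r)$ and $I_2(r)$ be the integrals of these two functions against $\beta g$. The sum of $|d\xi|^2$ over an orthonormal basis of covectors is $2$ on $S^2$. So the squared norm of the remaining kernel has integral $(|I_1|^2+|I_2|^2)/2\pi^3$ over the sphere of radius $r$.

In the strip $|\operatorname{Im}\lambda|\le1$, the function $g$ has a single pole $-i\eta'$, with $\eta'\sim\eta$ and residue $\sim i\eta$. On the boundary lines it is $O(\eta)$ times a rapidly decreasing function. Shifting contours for $g$ and subtracting the contribution of $(1-\beta)g$ gives, uniformly in $r\geq1$,
\[
|I_j(r)|=(\pi+o(1))\,\eta e^{-\eta'r}+O(\eta r^{-2}).
\]
Thus the integral in \eqref{moment} tends to $\frac1\pi\int_0^\infty\eta^2e^{-2\eta r}r\,dr=\frac1{4\pi}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{closed}]
By Proposition~\ref{uniform}, the functions $\partial_\eta f_\eta$ extend holomorphically to a fixed disc, where they are uniformly bounded. Integrating from $\eta$ to $\eta_0$ shows that the $f_\eta$ converge uniformly on a fixed complex disc as $\eta\to0$. So $\ln\det A_s$ is analytic near $0$, and its second derivative at $0$ is given by Lemma~\ref{kubo}. Now use Lemma~\ref{compare} and the fact that $f_N$ is even.
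\end{proof}

\begin{remark}
For a hyperbolic knot the harmonic norm diverges logarithmically in the cusp. This suggests that $R_K(s)$ has exact order $s^2\ln(1/|s|)$. We have not proved this.
\end{remark}

\appendix
\section{Uniform analyticity}

We prove Proposition~\ref{uniform}. We express $\partial_\eta f_\eta$ through the inverse $G$ of a self-adjoint block operator, as in Girko's Hermitization. The operator norm of $G$ diverges as $\eta\to0$, but a weaker norm stays bounded. We then find three equations for $G$ whose linearization is bounded below in that norm.

\subsection{Three equations}
Put
\[
H=\begin{pmatrix}\eta c_{-s}c_s&D_{-s}\\D_s&-\eta\end{pmatrix},\qquad H_0=\begin{pmatrix}0&D\\D&0\end{pmatrix}.
\]
The difference $H-H_0$ is entire in $s$. It has uniformly bounded propagation, and norm $O(|s|+\eta)$ for $|s|\le1$. For real $s$ with $|s|<s_0$, the operator $H$ is real and self-adjoint, with inverse
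\[
G=G(s,\eta)=\begin{pmatrix}\eta Q&QD_s^*\\D_sQ&\eta^{-1}(D_sQD_s^*-1)\end{pmatrix},\qquad Q=(D_s^*D_s+\eta^2c_s^*c_s)^{-1}.
\]
We have $c_sQc_s^*=B_s(T_s^*T_s)^{-1}B_s^*$ and $D_sQD_s^*=A_s(T_s^*T_s)^{-1}A_s^*$. As $A_s-1$ is of trace class, cyclicity of the trace gives
\begin{equation}\label{deta}
\partial_\eta f_\eta(s)=\tr(c_{-s}c_sG_{11})=-\tr G_{22}.
\end{equation}

Write $1-c=qD$, where $q=q(D)$ is bounded and has finite propagation. Since $D_{-s}G_{22}=-\eta c_{-s}c_sG_{12}$, we have $G_{22}=c_{-s}G_{22}-\eta q_{-s}c_{-s}c_sG_{12}$. Put
\[
\Lambda_{s,\eta}(Z)=\tr\big(c_{-s}c_sZ_{11}+c_{-s}Z_{22}-\eta q_{-s}c_{-s}c_sZ_{12}\big).
\]
Then for every bounded smooth function $\varphi$ with bounded gradient,
\begin{equation}\label{three}
HG=1,\qquad[\varphi,G]+G[\varphi,H]G=0,\qquad\Lambda_{s,\eta}(G)=0 .
\end{equation}

\subsection{Norms}
Let $|\gamma|=d(o,\gamma o)$ and $\Gamma_k=\{k\le|\gamma|<k+1\}$. We use Haagerup's inequality for hyperbolic groups \cite{Jol}: if $u$ and $u'$ are supported in $\Gamma_k$ and $\Gamma_l$, then
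\begin{equation}\label{haag}
\|u*u'\|_{l^2(\Gamma_m)}\le C\|u\|_2\|u'\|_2 .
\end{equation}
We recall the proof for this length function. Split each $\gamma\in\Gamma_m$ as $ab$, with $ao$ near the point of $[o,\gamma o]$ at distance $(k+m-l)/2$ from $o$. By thinness of triangles, every factorization of $\gamma$ in $\Gamma_k\Gamma_l$ is $(ax)(x^{-1}b)$ with $|x|=(k+l-m)/2+O(1)$. Apply Cauchy--Schwarz in $x$ and sum over $a$ and $b$. An element of $\Gamma_k$ has boundedly many factorizations $ax$ with these lengths, and similarly for $\Gamma_l$.

Fix a bounded fundamental domain $\cF\ni o$. For an equivariant operator $Z\colon L^2_c\to L^2_{\rm loc}$ put
\[
|Z|_m=\Big(\sum_{\gamma\in\Gamma_m}\|1_\cF Z1_{\gamma\cF}\|_{\rm op}^2\Big)^{1/2},\qquad\|Z\|_{(a)}=\sup_me^{-am}|Z|_m .
\]
Let $\mathcal B$ be the Banach space defined by $\|Z\|=\|Z\|_{(1/4)}$. It contains the operators with $\|Z\|_2<\infty$ and the bounded operators of finite propagation, and the latter act boundedly on it from both sides. The functionals $\Lambda_{s,\eta}$ and $Z\mapsto\tr(c_{-s}c_sZ_{11})$ pair finitely many blocks of $Z$ with trace class blocks. So they are continuous on $\mathcal B$ and entire in $(s,\eta)$.

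Let $L^2_\pm=e^{\pm r/3}L^2$. By \eqref{haag}, the part of $Z$ from $\Gamma_l\cF$ to $\Gamma_m\cF$ has operator norm at most $Ce^{(l+m)/4}\|Z\|$. Hence $Z\colon L^2_-\to L^2_+$ has norm at most $C\|Z\|$.

Fix a smooth function $\zeta$ on $[0,\infty)$, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. For a unit vector $e$ at a point $p$, consider the test function
\[
\varphi(x)=\zeta(d(p,x))\cos\angle_p(x,e),\qquad|d\varphi|\le Ce^{-d(p,\cdot)}.
\]
Let $\varphi_1,\varphi_2,\varphi_3$ come from an orthonormal basis at $o$. Let $\varphi_\gamma$ come from the unit tangent vector at the midpoint $p_\gamma$ of $[o,\gamma o]$, chosen arbitrarily if $\gamma=1$.

For a family of operators $X=(X_\varphi)$, define $|X|_m$ as above, using the blocks $1_\cF X_{\varphi_\gamma}1_{\gamma\cF}$. Put
\[
[\![X]\!]=\sup_me^{-m/4}|X|_m+\max_{i=1,2,3}\|X_{\varphi_i}\|_{L^2_-\to L^2_+}.
\]
For large $|\gamma|$, the function $\varphi_\gamma$ is within $\frac12$ of $-1$ on $\cF$ and within $\frac12$ of $1$ on $\gamma\cF$. So there is $m_0$ with
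\begin{equation}\label{poinc}
|Z|_m\le\big|[\varphi,Z]\big|_m\qquad(m\ge m_0).
\end{equation}

\begin{lemma}\label{quad}
Let $S$ be $H_0$ or a bounded equivariant operator of finite propagation. For $0\le a,a'\le\frac14$,
\[
\big|Z[\varphi,S]Z'\big|_m\le C_S\,e^{(a+a')m/2}\|Z\|_{(a)}\|Z'\|_{(a')},\qquad
[\![Z[\varphi,S]Z']\!]\le C_S\|Z\|\|Z'\| .
\]
For bounded $S$ with a given propagation bound, $C_S\le C\|S\|_{\rm op}$.
\end{lemma}

\begin{proof}
The commutator has finite propagation, and its blocks near $x$ have norm at most $C_Se^{-d(p,x)}$. In particular it maps $L^2_+$ to $L^2_-$. If $\gamma=\gamma_1\gamma_2\in\Gamma_m$ with $\gamma_1\in\Gamma_k$ and $\gamma_2\in\Gamma_l$, then
\[
d(p_\gamma,\gamma_1o)\ge n-1,\qquad\text{where }n=\max\{k,l\}-m/2 .
\]
By \eqref{haag}, the left side of the first inequality is at most
\[
C_S\|Z\|_{(a)}\|Z'\|_{(a')}\sum_{k+l\ge m-2}e^{-n+ak+a'l}.
\]
Each $n\ge-1$ arises from $O(n+2)$ pairs $(k,l)$, and $k,l\le m/2+n$. Since $a+a'\le\frac12$, the sum is $O(e^{(a+a')m/2})$. The second inequality follows.
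\end{proof}

\subsection{The limit at $s=0$}
For a smooth real $1$-form $\alpha$ on $S^2$, pulled back radially, put $u_\alpha=\zeta(r-1)(\alpha,-J\alpha)$, extended by zero on $r\le1$. Then $\varphi_iu_\alpha=u_{\xi_i\alpha}$, where the $\xi_i$ are the coordinate functions of $S^2$. Moreover $u_\alpha=O(e^{-r})$ lies in $L^2_+$, and $H_0u_\alpha=O(e^{-2r})$ lies in $L^2_-$.

\begin{lemma}\label{limit}
As $\eta\to0$, $G(0,\eta)$ converges in $\|\cdot\|_{(1/8)}$ to an operator $G_0$ with diagonal entries $\pi\Phi_0$ and $-\pi\Phi_0$. It satisfies $G_0H_0u_\alpha=u_\alpha$. All Taylor coefficients of $G(s,\eta)$ at $s=0$ belong to $\mathcal B$.
\end{lemma}

\begin{proof}
The operator $G(0,\eta)$ is the function
\[
\frac1{\lambda^2+\eta^2c^2}\begin{pmatrix}\eta&\lambda\\\lambda&-\eta c^2\end{pmatrix}
\]
of $D$. Split it using the cutoff $\beta$ from Lemma~\ref{kubo}. After $q$ is subtracted from the off-diagonal entries, the part away from $0$ converges in $L^2((1+\lambda^2)d\lambda)$, hence in $\|\cdot\|_2$. The entries of the part near $0$ converge in the dual norm of $C^1[-1,1]$ to $\pm\pi\delta_0$ and to the principal value of $\beta/\lambda$. By the bound after \eqref{Phi}, their kernels converge with error $o(1)(1+r)e^{-r}$. This proves convergence in $\|\cdot\|_{(1/8)}$.

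By the same argument, the inverse of $\widetilde H=\left(\begin{smallmatrix}\eta&D\\D&-\eta\end{smallmatrix}\right)$ converges to the same $G_0$. From $*(dr\wedge\alpha)=J\alpha$ and $J^2=-1$ we get $\widetilde H(e^{-\eta r}u_\alpha)=e^{-\eta r}H_0u_\alpha$. Apply $\widetilde H^{-1}$ and let $\eta\to0$ to obtain $u_\alpha=G_0H_0u_\alpha$.

Finally, for fixed $\eta$, $G(0,\eta)$ is the sum of a bounded operator of finite propagation and a bounded operator of finite $\|\cdot\|_2$-norm. Such sums form an algebra contained in $\mathcal B$. By the Neumann series, it contains all the Taylor coefficients.
\end{proof}

\subsection{The linearized equations}
Put $\Lambda=\Lambda_{0,0}$ and
\[
(\cL Z)_\varphi=[\varphi,Z]+G_0[\varphi,H_0]Z+Z[\varphi,H_0]G_0 .
\]

\begin{lemma}\label{inj}
Let $Z\in\mathcal B$ be real and symmetric. If $H_0Z=0$, $\Lambda Z=0$ and $(\cL Z)_{\varphi_i}=0$ for $i=1,2,3$, then $Z=0$.
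\end{lemma}

\begin{proof}
We first ignore the condition $\Lambda Z=0$. Consider the continuous symmetric bilinear form
\[
\mathsf b(\alpha,\alpha')=\langle ZH_0u_\alpha,H_0u_{\alpha'}\rangle
\]
on smooth $1$-forms of $S^2$.

\emph{The form $\mathsf b$ determines $Z$.} Suppose that $\psi\in L^2_+$ satisfies $H_0\psi=0$ and is orthogonal to all $H_0u_\alpha$. Its function components are harmonic. The spherical means of their squares are non-decreasing, so membership in $L^2_+$ forces them to vanish. Thus $\psi=(dv_1,dv_2)$ with $v_1,v_2$ harmonic.

Take $\alpha=d\xi$ and $\alpha=Jd\xi$ for a non-constant spherical harmonic $\xi$. Stokes' theorem gives $\int_{S^2}v_j(r,\cdot)\,\xi\to0$ as $r\to\infty$. By the radial equation, this coefficient is a multiple of a positive increasing function of $r$. So it vanishes identically, and $\psi=0$. If $\mathsf b=0$, this applies first to $\psi=ZH_0u_\alpha$. By symmetry it then applies to $\psi=Zu$ for every $u\in L^2_-$.

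\emph{The form $\mathsf b$ is $\Gamma$-invariant.} An element $\gamma$ acts conformally on the closed Poincar\'e ball. So $u=\gamma^*u_\alpha-u_{\gamma^*\alpha}$ is smooth on the closed ball and vanishes on its boundary. Hence $u$ and $H_0u$ are $O(e^{-2r})$. By symmetry $ZH_0$ vanishes on compactly supported sections, and cutting off $u$ gives $ZH_0u=0$. Invariance follows from the equivariance of $Z$ and $H_0$.

\emph{The form $\mathsf b$ is local.} Use $G_0H_0u_\alpha=u_\alpha$ and the skew-symmetry of $[\varphi_i,H_0]$. They give
\[
0=\langle(\cL Z)_{\varphi_i}H_0u_\alpha,H_0u_{\alpha'}\rangle=\mathsf b(\alpha,\xi_i\alpha')-\mathsf b(\xi_i\alpha,\alpha').
\]
Polynomials are dense in $C^\infty(S^2)$, so the same holds for every smooth function in place of $\xi_i$. Thus $\mathsf b(\alpha,\alpha')=\mu(\alpha\cdot\alpha')$ for a continuous $\Gamma$-invariant functional $\mu$ on smooth symmetric $2$-tensors. After complexification these tensors split into the types $dz\,d\bar z$, $dz^2$ and $d\bar z^2$.

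Tensors of the first type are densities. The value of $\mu$ on the visual density of $x\in\HH$ is a $\Gamma$-invariant harmonic function of $x$, hence constant. The Poisson transform is injective on distributions. So $\mu$ is a multiple of integration on this type.

For $\kappa$ of type $dz^2$, the function $u(g)=\mu(g\kappa)$ is smooth on the compact space $\Gamma\backslash\mathrm{PSL}_2(\C)$. The holomorphic and antiholomorphic Casimir operators $\mathcal C,\overline{\mathcal C}$ act on tensors of type $dz^ad\bar z^b$ by $a(a-1)$ and $b(b-1)$. On the quotient they are adjoint to each other. So $2\langle u,u\rangle=\langle\mathcal Cu,u\rangle=\langle u,\overline{\mathcal C}u\rangle=0$. Hence $\mu$ vanishes on this type, and likewise on its conjugate.

The solutions $Z$ therefore form a space of dimension at most one. Let $\epsilon=\diag(1,-1)$, which anticommutes with $H_0$. The limit of \eqref{three} gives $[\varphi,G_0]+G_0[\varphi,H_0]G_0=0$. It follows that
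\[
Z=\epsilon G_0+G_0\epsilon=2\pi\diag(\Phi_0,\Phi_0)
\]
is a solution. For this solution $\Lambda Z=2\Vol(N)/\pi\neq0$, which proves the lemma.
\end{proof}

\begin{lemma}\label{apriori}
Every real symmetric $Z\in\mathcal B$ with $H_0Z\in\mathcal B$ satisfies
\[
\|Z\|\le C\big(\|H_0Z\|+[\![\cL Z]\!]+|\Lambda Z|\big).
\]
\end{lemma}

\begin{proof}
Otherwise there are $Z^{(n)}$ of norm $1$ for which the three terms on the right tend to $0$. From $1-c=qD$ and symmetry we get $\|Z^{(n)}-cZ^{(n)}c\|\to0$. The blocks of $c$ are compact, and $c$ has finite propagation. So, along a subsequence, every block of $Z^{(n)}$ converges in operator norm.

Apply \eqref{poinc}, and Lemma~\ref{quad} with exponents $\frac18$ and $\frac14$. We obtain
\[
e^{-m/4}|Z^{(n)}|_m\le[\![\cL Z^{(n)}]\!]+Ce^{-m/16}\qquad(m\ge m_0).
\]
Hence the subsequence converges in $\mathcal B$. Its limit has norm $1$, which contradicts Lemma~\ref{inj}.
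\end{proof}

\begin{proof}[Proof of Proposition~\ref{uniform}]
Write $G(s,\eta)=\sum s^nZ_n$. Each $Z_n$ is real and symmetric. Let $z_n=\|Z_n\|$ for $n\ge1$, and let $z_0\ge1$ bound $\|Z_0\|$ for all small $\eta$.

For $n\ge1$, take the coefficient of $s^n$ in the three equations \eqref{three}. By Lemmas~\ref{quad} and \ref{limit}, the terms containing $Z_n$ differ from $H_0Z_n$, $\cL Z_n$ and $\Lambda Z_n$ by $o(1)z_n$ as $\eta\to0$, uniformly in $n$. By Cauchy's estimate, the Taylor coefficients of $H-H_0$ and of $\Lambda_{s,\eta}$ are uniformly bounded. So Lemma~\ref{apriori} gives $\eta_0$ and $C$ such that
\[
z_n\le C\sum_{\substack{i+k\le n\\ i,k<n}}z_iz_k\qquad(n\ge1,\ \eta\le\eta_0).
\]
By induction, $\sum_{n\ge1}z_ns^n$ is majorized by the solution of
\[
W=C\Big(W^2+\frac s{1-s}(z_0+W)^2\Big),\qquad W(0)=0.
\]
This solution does not depend on $\eta$, and it is analytic near $0$ by the implicit function theorem. Hence $z_n\le C^{n+1}$, and \eqref{deta} finishes the proof.
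\end{proof}

\end{document}
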